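\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathscr A}
\newcommand{\cR}{\mathscr R}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cD}{\mathscr D}
\newcommand{\cF}{\mathscr F}
\newcommand{\cH}{\mathscr H}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Unitarity of theta lifts]{Unitarity of theta lifts beyond the stable range}
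\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theta lifting from $\mathrm{Sp}(2n,\R)$ to $\mathrm O(p,q)$ is known to preserve unitarity in the stable range $\min(p,q)\geq 2n$. Is it enough that one of $p$ and $q$ is large? We show that it is: if $\max(p,q)>2n$, then the full theta lift of every irreducible unitary representation is either zero, or irreducible and unitary. For $pq\neq 0$ this condition is also necessary. We obtain the corresponding classification for the lifts to $\mathrm U(p,q)$ and $\mathrm{Sp}(p,q)$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Jian-Shu Li proved in \cite{Li1} that Howe's theta correspondence \cite{Ho2} carries unitary representations to unitary representations when the dual pair is in the stable range. Loke and Ma \cite{LM} later showed that, with one exception, even the full theta lift is then irreducible and unitary. The purpose of this paper is to find all dual pairs for which this stronger statement holds, when the target group is $\mathrm O(p,q)$, $\mathrm U(p,q)$ or $\mathrm{Sp}(p,q)$. The stable range requires both $p$ and $q$ to be large, and it turns out that only one of them has to be. The proof constructs the inner product from the Schur orthogonality relations for holomorphic discrete series.

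We now fix the setting. Let $D$ be $\R$, $\C$ or $\HH$ with its standard conjugation, and put $\delta:=\dim_\R D$. Let $U$ be a nonzero skew-Hermitian space and $V$ a nonzero Hermitian space, both of them finite-dimensional right $D$-vector spaces. Write $(p,q)$ for the signature of $V$. Changing the signs of both forms if necessary, we assume throughout that
\[
  p\geq q .
\]
The real vector space $W:=\Hom_D(U,V)$ carries the symplectic form $\re\tr(w_1^*w_2)$, and the isometry groups $G:=\mathrm G(U)$ and $G':=\mathrm G(V)$ form a dual pair in $\mathrm{Sp}(W)$. Put
\begin{equation}\label{defd}
  d(U):=\dim U-2+\frac{2}{\delta}.
\end{equation}
Table \ref{table1} lists these dual pairs and compares the stable range with the condition $p>d(U)$.

\begin{table}[ht]
\small
\begin{tabular}{|c|c|c|c|}
\hline
$D$ & $(G,G')$ & Stable range & $p>d(U)$\\
\hline
$\R$ & $(\mathrm{Sp}(2n,\R),\mathrm O(p,q))$ & $\min(p,q)\geq 2n$ & $\max(p,q)\geq 2n+1$\\
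\hline
$\C$ & $(\mathrm U(a,b),\mathrm U(p,q))$ & $\min(p,q)\geq a+b$ & $\max(p,q)\geq a+b$\\
\hline
$\HH$ & $(\mathrm O^*(2n),\mathrm{Sp}(p,q))$ & $\min(p,q)\geq n$ & $\max(p,q)\geq n-1$\\
\hline
\end{tabular}
\vspace{0.1cm}
\caption{\small The dual pairs and the two ranges}\label{table1}
\end{table}

A tilde indicates the inverse image of a subgroup in the metaplectic group. Fix a nontrivial unitary character of $\R$. Let $\cY$ be the Hilbert space of the associated oscillator representation, and $\omega$ its space of smooth vectors. Denote by $\Irr(\wt G)$ the set of classes of irreducible Casselman--Wallach representations of $\wt G$. The full theta lift of $\pi\in\Irr(\wt G)$ is the Hausdorff coinvariant space
\[
  \Theta(\pi):=(\omega\hot\pi^\vee)_{\wt G}.
\]
By \cite{Ho2}, it is a Casselman--Wallach representation of $\wt G'$, and if it is nonzero, it has a unique irreducible quotient $\theta(\pi)$. If it is zero, we put $\theta(\pi):=0$. We count the zero representation as unitarizable. Our main result is the following.

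\begin{thm}\label{main}
The following two conditions are equivalent.
\begin{itemize}
\item[(a)] $\Theta(\pi)$ is unitarizable for every unitarizable $\pi\in\Irr(\wt G)$.
\item[(b)] One of $G$ and $G'$ is compact, or $p>d(U)$.
\end{itemize}
When they hold, $\Theta(\pi)=\theta(\pi)$ for every unitarizable $\pi\in\Irr(\wt G)$.
\end{thm}

Thus for a given $G$ there are only finitely many signatures for which (a) fails. The exception in the theorem of Loke and Ma, the pair $(\mathrm{Sp}(2n,\R),\mathrm O(2n,2n))$, is the only one of them that lies in the stable range. Bao and Sun \cite{BS} proved that the smooth and algebraic theta correspondences coincide when $D\neq\HH$. In these cases the algebraic correspondence therefore also preserves unitarity for $p>d(U)$.

The inner product on the lift is given by an explicit formula. Write $V=V_+\oplus V_-$ as the orthogonal sum of a positive definite and a negative definite subspace, and put
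\[
  K_\pm:=\mathrm G(V_\pm),\qquad K':=K_+\times K_-,\qquad W_\pm:=\Hom_D(U,V_\pm).
\]
Then $\omega=\omega_+\hot\omega_-$, where $\omega_\pm\subset\cY_\pm$ is the oscillator representation attached to $W_\pm$. Whenever $G$ has to act on the two factors separately, we pass to a suitable finite cover. By \cite{KV,Ho2}, there is a Hilbert space decomposition
\begin{equation}\label{compactpair}
  \cY_+=\bigoplus_\tau \cD_\tau\otimes\tau ,
\end{equation}
where $\tau$ runs over a set of irreducible representations of $\wt K_+$, and each $\cD_\tau$ is an irreducible unitary representation of a double cover of $G$. The $\tau$-isotypic component of $\omega_+$ is $\cD_\tau^\infty\otimes\tau$, where $\cD^\infty_\tau$ is the space of smooth vectors. When $p>d(U)$, every $\cD_\tau$ is square-integrable (see Lemma \ref{conv}). We write $\deg\cD_\tau$ for its formal degree with respect to a fixed Haar measure on $G$.

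Let $\pi\in\Irr(\wt G)$ be unitarizable, with Hilbert space completion $\cH_\pi$. The continuous dual of $\Theta(\pi)$ is $\Hom_{\wt G}(\omega,\pi)$. Hence the space $E(\pi)$ of $\wt K'$-finite vectors in $\Hom_{\wt G}(\omega,\pi)$ is the Harish-Chandra module of $\Theta(\pi)^\vee$. For $T\in E(\pi)$ and $\xi\in\cD_\tau^\infty$, define
\[
  T_\xi:\tau\otimes\omega_-\rightarrow\cH_\pi,\qquad x\mapsto T(\xi\otimes x).
\]

\begin{thm}\label{formula}
Assume that $p>d(U)$ and $q\geq1$, and let $\pi\in\Irr(\wt G)$ be unitarizable. Then every $T_\xi$ extends to a Hilbert--Schmidt operator from $\tau\otimes\cY_-$ to $\cH_\pi$. Choose a unit vector $\xi_\tau\in\cD^\infty_\tau$ for each $\tau$. Then the finite sum
\begin{equation}\label{beta}
  \beta(T,T'):=\sum_\tau \deg\cD_\tau\cdot\langle T_{\xi_\tau},T'_{\xi_\tau}\rangle_{\mathrm{HS}}
\end{equation}
is independent of these choices, and it is an invariant inner product on $E(\pi)$.
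\end{thm}

Outside the stable range a lift may vanish. Theorem \ref{formula} gives the following criterion.

\begin{cor}\label{occur}
Under the assumptions of Theorem $\ref{formula}$, $\theta(\pi)\neq0$ if and only if some $\cD_\tau$ in \eqref{compactpair} is a subrepresentation of the Hilbert space tensor product of $\cH_\pi$ and $\overline{\cY_-}$.
\end{cor}

Earlier general results on unitarity outside the stable range are due to Przebinda \cite{Pr1}, He \cite{He}, Harris, Li and Sun \cite{HLS}, and Barbasch, Ma, Sun and Zhu \cite[Section 6]{BMSZ}; see \cite{Zh} for an exposition. They place growth conditions on $\pi$, so that the product of matrix coefficients of $\omega$ and $\pi^\vee$ can be integrated over $G$ as in \cite{Li1}. The nonvanishing of that integral is then a separate problem. Theorem \ref{formula} needs no growth condition, and its range includes pairs with $p+q\leq 2d(U)$, for which the matrix coefficients of $\omega$ are not integrable on $G$.

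We never integrate a matrix coefficient of $\pi$. Instead, we view $T^*T$ as a linear functional on the theta lift $\cR$ of the trivial representation to the doubled group $\mathrm G(V\oplus V^-)$, following the doubling method of Rallis \cite{Ra}. The results of \cite{Li1} and \cite{LM} are used only for this one lift. Schur orthogonality provides positive operators on $\omega$ whose $G$-averages tend to the identity. The main point is a regularity property of $\cR$ which allows us to evaluate $T^*T$ on the limit. Compact dual pairs and holomorphic discrete series were used in other ways in \cite{Ho1,Li2,LM}.

Theorem \ref{main} concerns smooth full lifts. When (b) fails, $\theta(\pi)$ may still be unitarizable, and we do not decide when this happens. Nor do we treat lifts to $\mathrm{Sp}(2n,\R)$, to $\mathrm O^*(2n)$, or to complex groups.

If $G'$ is compact, then (a) is obvious. If $G$ is compact, then $\Theta(\pi)$ is a multiplicity space in $\omega$, and (a) holds again. Moreover, a unitarizable representation of finite length is semisimple, so the last assertion of Theorem \ref{main} follows from (a) and the uniqueness of the irreducible quotient. It therefore remains to prove Theorem \ref{formula} and the implication (a)$\Rightarrow$(b). This is done in Sections \ref{secproof} and \ref{secfail}, respectively. Section \ref{secdouble} establishes the required properties of $\cR$.

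\section{The doubled dual pair}\label{secdouble}

\subsection{Smoothing operators}\label{smoothing}
Put $\cA:=\omega\hot\overline\omega$. We identify $u\otimes\overline v$ with the operator $x\mapsto\langle x,v\rangle u$ on $\cY$. Then $\cA$ consists of trace class operators, and the trace norm $\|\cdot\|_1$ is continuous on it. The group $G$ acts on $\cA$ by conjugation, and we write this action as $A\mapsto gAg^{-1}$.

Let $V^-$ be the space $V$ with the negative of its form, and put
\[
  \mathbb V:=V\oplus V^-,\qquad \mathbb G:=\mathrm G(\mathbb V).
\]
Then $\cA$ is the smooth oscillator representation of the dual pair $(G,\mathbb G)$, with invariant inner product $\tr(AB^*)$. The resulting action of $\wt G$ differs from conjugation by a character of finite order. The group $H:=\wt G'\times\wt G'$ acts through $\wt{\mathbb G}$, by
\[
  (g_1,g_2)\cdot A=\omega(g_1)A\,\omega(g_2)^{-1}.
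\]

For $w\in W$, let $\omega(w)$ be the operator given by the element $(w,0)$ of the Heisenberg group. The Weyl transform
\[
  f\mapsto\omega(f):=\int_W f(w)\,\omega(w)\,dw
\]
is a topological isomorphism from the Schwartz space $\mathcal S(W)$ onto $\cA$ (see \cite{Fo}). It identifies $\cA$ with the Schr\"odinger model attached to the diagonal $V^\triangle\subset\mathbb V$. We shall use the following standard features of this model.
\begin{itemize}
\item The group $G$ acts on $\mathcal S(W)$ through its linear action on $W$. Up to positive constants, $\tr(AB^*)$ is the $L^2$ inner product and the trace is evaluation at $0$.
\item Each element of the Lie algebra of the stabilizer of $V^\triangle$ acts as the sum of a constant, a linear vector field, and the multiplication by a quadratic form.
\item If $h$ lies in the identity component of the inverse image of this stabilizer, then
\begin{equation}\label{trace}
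  \tr(h\cdot A)=\bigl|{\det}_\R(h|_{V^\triangle})\bigr|^{\dim U/2}\,\tr(A).
\end{equation}
\end{itemize}
All of this applies equally to $V_\pm$ in place of $V$. We then write $\cA_\pm$ for $\cA$, so that $\cA=\cA_+\hot\cA_-$.

\subsection{The lift of the trivial representation}
The following estimate is well known (\emph{cf}. \cite{Li1}).

\begin{lem}\label{conv}
If $\dim V>d(U)$, then the integral
\begin{equation}\label{liform}
  (A,B):=\int_G\tr(gAg^{-1}B^*)\,dg
\end{equation}
converges absolutely and defines a continuous Hermitian form on $\cA$. If $p>d(U)$, then every $\cD_\tau$ is square-integrable.
\end{lem}

\begin{proof}
Write $g=kxk'$ by the Cartan decomposition of $G$. Here $x$ acts on $U$ with eigenvalues $x_1^{\pm1},\dots,x_r^{\pm1},1,\dots,1$, where $x_1\geq\dots\geq x_r\geq1$. Each $x_i^{\pm1}$ acts on a subspace of $W$ of real dimension $\delta\dim V$. Hence there is a continuous seminorm $\mu$ on $\mathcal S(W)$ such that
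\[
  \int_W|f_1(g^{-1}w)f_2(w)|\,dw\leq\mu(f_1)\mu(f_2)\prod_i x_i^{-\delta\dim V}.
\]
The density of the Haar measure with respect to $\prod_i dx_i/x_i$ is bounded by a multiple of $\prod_i x_i^{2\rho_i}$. From the restricted root systems one finds
\[
  2\rho_i\leq2\rho_1=\delta(\dim U-2)+2=\delta\, d(U).
\]
This proves the first assertion. For the second, apply the first to $V_+$, with $A=B=u\otimes\overline u$ and $u\in\cD_\tau^\infty\otimes\tau$. The integrand is then $|\langle gu,u\rangle|^2$.
\end{proof}

For the rest of this section and in Section \ref{secproof}, assume that $p>d(U)$ and $q\geq1$. Then $\dim V\geq\dim U$, and the inequality is strict if $D=\R$. Let $\cR$ be the Hausdorff coinvariant space of $\cA$ under conjugation by $G$, and write $[A]\in\cR$ for the class of $A\in\cA$.

\begin{lem}\label{irred}
The space $\cR$ is an irreducible Casselman--Wallach representation of $\wt{\mathbb G}$, and \eqref{liform} descends to an invariant inner product on $\cR$.
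\end{lem}

\begin{proof}
The space $\cR$ is the full lift of a unitary character of $\wt G$, and the pair $(G,\mathbb G)$ is in the stable range. By \cite[Theorem A]{LM}, in the stable range the algebraic full lift of an irreducible unitarizable module is irreducible, unless the pair is $(\mathrm{Sp}(2n,\R),\mathrm O(2n,2n))$ and the module is one-dimensional. That exception does not occur here. The Harish-Chandra module of $\cR$ is a quotient of the algebraic full lift, so $\cR$ is irreducible or zero.

The form \eqref{liform} clearly descends to $\cR$ and is $\wt{\mathbb G}$-invariant. The group $G$ acts freely and properly on the open conull set $W^\circ\subset W$ of injective maps. Up to a positive constant,
\[
  (\omega(f),\omega(f))=\int_{G\backslash W^\circ}\Bigl|\int_Gf(gw)\,dg\Bigr|^2dw .
\]
Thus the form is nonzero and positive semi-definite. By irreducibility it is positive definite on $\cR$.
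\end{proof}

By the Casselman--Wallach theorem (see \cite[Chapter 11]{Wa} or \cite{BK}), $\cR$ is topologically the space of smooth vectors in its Hilbert space completion.

\subsection{A regularity property}
Write $\mathbb V=V_1\oplus V_2\oplus V_3\oplus V_4$, where
\[
  V_1:=V_+,\quad V_2:=V_-,\quad V_3:=(V_+)^-,\quad V_4:=(V_-)^- .
\]
For $I\subset\{1,2,3,4\}$, let $\g_I$ be the Lie algebra of the isometry group of $V_I:=\bigoplus_{i\in I}V_i$. Let $C_I$ be its Casimir element with respect to the form $\re\tr(XY)$. The Lie algebra of $\mathbb G$ is $\mathfrak G:=\g_{1234}$, that of $H$ is $\h:=\g_{12}\oplus\g_{34}$, and $\g_{14}\oplus\g_{23}$ is a maximal compact subalgebra of $\mathfrak G$. Let
\[
  \q\subset\g_{24}
\]
be the stabilizer of the diagonal in $V_2\oplus V_4$. It acts on $\cA=\cA_+\hot\cA_-$ through the second factor. We write $\cU$ for complexified enveloping algebras and $\cU_j$ for their standard filtrations.

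The element $\Delta:=1+C_{14}+C_{23}$ acts on each isotypic component of $\cR$ under the maximal compact subgroup by a scalar $\geq1$. For $s\in\mathbb Z$, let $\cR^s$ be the completion of $\cR$ under the norm $\|\Delta^{s/2}x\|$. Since $C_{1234}$ acts by a scalar, these are the usual Sobolev spaces of a unitary representation (see \cite{Ne,BK}). In particular:
\begin{itemize}
\item the norms of the spaces $\cR^s$ define the topology of $\cR=\bigcap_s\cR^s$, and $\cR^{-s}$ is the anti-dual of $\cR^s$;
\item each element of $\mathfrak G$ maps $\cR^s$ continuously to $\cR^{s-1}$;
\item $\wt{\mathbb G}$ acts on each $\cR^s$ with locally bounded operator norms.
\end{itemize}

The aim of this subsection is the following proposition. It is an analogue of H\"ormander's criterion for multiplying distributions with transversal wave front sets \cite[Section 8.2]{Hor}.

\begin{prop}\label{reg}
Let $s\in\mathbb Z$, and let $\mathscr X$ be a subset of $\cR$ such that $v\cdot\mathscr X$ is bounded in $\cR^s$ for each $v\in\cU(\q)$. Then for every $\varphi\in C_c^\infty(H)$ and every $N\in\mathbb Z$, the set $\varphi\cdot\mathscr X$ is bounded in $\cR^N$.
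\end{prop}

The subspace $\h+\q$ is in general much smaller than $\mathfrak G$. The missing directions are controlled by the following identity.

\begin{lem}\label{casimir}
There are finitely many $u_i\in\cU(\h)$ and $v_i\in\cU_2(\q)$ such that $\Delta=\sum_iu_iv_i$ as operators on $\cR$.
\end{lem}

\begin{proof}
Let $I^c$ be the complement of $I$. Then $\cA$ is the completed tensor product of the oscillator representations attached to $V_I$ and $V_{I^c}$. For $X$ in the Lie algebra $\g$ of $G$, write $X_I$ and $X_{I^c}$ for its actions on the two factors. Choose an orthogonal basis $\{X^j\}$ of $\g$ with $\re\tr(X^jX^j)=\epsilon_j=\pm1$.

In the oscillator representation of a dual pair, the Casimir elements of the two members with respect to the trace forms act by operators which differ by a constant. This is the quadratic part of the correspondence of infinitesimal characters \cite{Pr2}. Hence, up to an additive constant, $C_I-C_{I^c}$ acts on $\cA$ as
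\[
  \sum_j\epsilon_j\bigl((X^j_I)^2-(X^j_{I^c})^2\bigr)=\sum_j\epsilon_j\,(X^j_I+X^j_{I^c})(X^j_I-X^j_{I^c}).
\]
The right-hand side maps $\cA$ into $\g\cdot\cA$, which has zero image in $\cR$. Therefore $C_I-C_{I^c}$ acts on $\cR$ by a scalar.

Write $\equiv$ for equality on $\cR$ up to an additive constant. The block decomposition of $\g_{124}$ gives
\[
  C_{124}=C_{12}+C_{14}+C_{24}-C_1-C_2-C_4 .
\]
Since $C_{124}\equiv C_3$ and $C_{23}\equiv C_{14}$, we obtain
\[
  \Delta\equiv2\,(C_1+C_2+C_3+C_4-C_{12}-C_{24}).
\]
All terms on the right except $C_{24}$ belong to $\cU(\h)$. The subalgebra $\g_2\oplus\g_4$ of $\h$ is maximal compact in $\g_{24}$, and $\q$ is parabolic in $\g_{24}$. Thus $\g_{24}=(\g_2\oplus\g_4)+\q$, and $C_{24}\in\cU(\h)\,\cU_2(\q)$ by the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{reg}$]
For $k\in\mathbb Z$, let $\Psi^k$ be the span of those operators on $\cR$ which are products, in any order, of $i$ elements of $\mathfrak G$ and $j$ copies of $\Delta^{-1}$, with $i-2j\leq k$. Each element of $\Psi^k$ is continuous from $\cR^s$ to $\cR^{s-k}$. For $X\in\mathfrak G$ we have
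\[
  [X,\Delta^{-1}]=-\Delta^{-1}[X,\Delta]\Delta^{-1}\in\Psi^{-2}.
\]
Hence $[\mathfrak G,\Psi^k]\subset\Psi^k$, and so $[\cU_2(\mathfrak G),\Psi^k]\subset\Psi^{k+1}$.

Let $L\in\Psi^k$. By Lemma \ref{casimir},
\[
  L=\Delta\,(\Delta^{-1}L)=\sum_iu_i\,(\Delta^{-1}L)\,v_i+\sum_iu_i\,[v_i,\Delta^{-1}L].
\]
Both $\Delta^{-1}L$ and $[v_i,\Delta^{-1}L]$ belong to $\Psi^{k-1}$. Thus $\Psi^k\subset\cU(\h)\,\Psi^{k-1}\,\cU(\q)$. Starting from $1\in\Psi^0$ and iterating, we obtain a finite sum
\[
  1=\sum_ju'_jL_jv'_j,\qquad u'_j\in\cU(\h),\quad L_j\in\Psi^{s-N},\quad v_j'\in\cU(\q).
\]
Consequently $\varphi\cdot x=\sum_j(\varphi*u'_j)\cdot L_jv'_jx$ for all $x\in\cR$. Each set $L_jv'_j\mathscr X$ is bounded in $\cR^N$, and each $\varphi*u_j'\in C_c^\infty(H)$ acts on $\cR^N$ by a bounded operator. The proposition follows.
\end{proof}

\section{A proof of Theorem \ref{formula}}\label{secproof}

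\subsection{Positive approximations of the identity}
For each $\tau$ in \eqref{compactpair}, let $e_\tau$ be the projection of $\cY$ onto its $\tau$-isotypic component, and define a positive operator of finite rank by
\[
  P_\tau:=\deg\cD_\tau\cdot(\xi_\tau\otimes\overline{\xi_\tau})\otimes1_\tau\in\cA_+ .
\]

\begin{lem}\label{schur}
For all $S\in\cA_-$ and $B\in\cA$,
\begin{equation}\label{weakbound}
  |(P_\tau\otimes S,B)|\leq\|S\|\cdot\|B\|_1 ,
\end{equation}
where $\|S\|$ is the operator norm. If $S_t\in\cA_-$ have bounded operator norms and converge strongly to $1$ as $t\to0$, then $(P_\tau\otimes S_t,B)\to\tr(e_\tau B^*)$.
\end{lem}

\begin{proof}
Put $Q:=P_\tau^{1/2}\otimes1$, a bounded operator on $\cY$. By the Schur orthogonality relations for $\cD_\tau$,
\begin{equation}\label{orth}
  \int_G\langle gQ^2g^{-1}x,y\rangle\,dg=\langle e_\tau x,y\rangle,\qquad x,y\in\cY .
\end{equation}
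Write $B^*=\sum_i\sigma_i\,x_i\otimes\overline{y_i}$ with unit vectors $x_i,y_i\in\cY$, where $\sigma_i\geq0$ and $\sum_i\sigma_i=\|B\|_1$. Since $P_\tau\otimes S=Q(1\otimes S)Q$, we have
\[
  |\tr(g(P_\tau\otimes S)g^{-1}B^*)|\leq\|S\|\sum_i\sigma_i\,\|Qg^{-1}x_i\|\,\|Qg^{-1}y_i\| .
\]
By \eqref{orth} and the Cauchy--Schwarz inequality, the integral of the last sum over $G$ is at most $\|B\|_1$. This proves \eqref{weakbound}. The second assertion follows from the same bound, dominated convergence, and \eqref{orth}.
\end{proof}

Let $\{w_j\}$ be an orthonormal basis of $\cY_-$ consisting of Hermite functions, and let $n_j$ be the degree of $w_j$. For $0<t<1$, put
\begin{equation}\label{defS}
  S_t:=(1+t^2)^{-\frac12\dim W_-}\sum_j\Bigl(\frac{1-t^2}{1+t^2}\Bigr)^{n_j}w_j\otimes\overline{w_j}.
\end{equation}
This series converges in $\cA_-$, and each of its coefficients increases to $1$ as $t\to0$.

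\begin{lem}\label{gauss}
For each $v\in\cU(\q)$, the operator norm of $v\cdot S_t$ is bounded for $0<t<1$.
\end{lem}

\begin{proof}
For $f\in\mathcal S(W_-)$, put $f_t(w):=t^{-\dim W_-}f(w/t)$. Mehler's formula (see \cite{Fo}) says that $S_t=\omega_-(\gamma_t)$ for a certain Gaussian $\gamma$ on $W_-$ with integral one. By Section \ref{smoothing}, an element of $\q$ acts on $\mathcal S(W_-)$ as $c+Y+m$, where $c$ is a constant, $Y$ is a linear vector field, and $m$ is a quadratic form. We have
\[
  (c+Y+m)f_t=\bigl((c+Y+t^2m)f\bigr)_t .
\]
Therefore $v\cdot\gamma_t$ is a finite sum of terms $t^{2i}f_t$, with $i\geq0$ and $f\in\mathcal S(W_-)$ independent of $t$. Since $\|\omega_-(f_t)\|\leq\|f\|_{L^1}$, the lemma follows.
\end{proof}

For a finite set $F$ of representations $\tau$ in \eqref{compactpair}, put
\[
  e_F:=\sum_{\tau\in F}e_\tau\qquad\textrm{and}\qquad A_{F,t}:=\sum_{\tau\in F}P_\tau\otimes S_t\in\cA .
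\]
Let $\mathscr C$ be the space of right $\wt K'$-finite functions in $C_c^\infty(\wt G')$. Each $\varphi\in\mathscr C$ satisfies $\omega(\varphi)e_F=\omega(\varphi)$ for all sufficiently large $F$.

\begin{prop}\label{limit}
Let $\varphi_1,\varphi_2\in\mathscr C$. There is a unique element $r(\varphi_1,\varphi_2)\in\cR$ such that
\begin{equation}\label{defr}
  (r(\varphi_1,\varphi_2),[B])=\tr\bigl(\omega(\varphi_1)\omega(\varphi_2)^*B^*\bigr)\quad\textrm{for all }B\in\cA .
\end{equation}
If $\omega(\varphi_1)e_F=\omega(\varphi_1)$, then for every continuous linear functional $\eta$ on $\cR$,
\[
  \lim_{t\to0}\eta\bigl([\omega(\varphi_1)A_{F,t}\,\omega(\varphi_2)^*]\bigr)=\eta(r(\varphi_1,\varphi_2)).
\]
\end{prop}

\begin{proof}
The trace norm on $\cA$ induces a continuous quotient seminorm on $\cR$. This seminorm is bounded by a multiple of the norm of $\cR^s$ for some $s$. By \eqref{weakbound}, the norm of $[P_\tau\otimes S]$ in $\cR^{-s}$ is therefore at most a constant times $\|S\|$, uniformly in $S\in\cA_-$. In view of Lemma \ref{gauss}, the set $\{v\cdot[A_{F,t}]\mid0<t<1\}$ is bounded in $\cR^{-s}$ for each $v\in\cU(\q)$. By Proposition \ref{reg}, the elements
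\[
  x_t:=[\omega(\varphi_1)A_{F,t}\,\omega(\varphi_2)^*]=(\varphi_1\otimes\overline{\varphi_2})\cdot[A_{F,t}]
\]
form a bounded family in every $\cR^N$.

On the other hand, Lemma \ref{schur} shows that for each $B\in\cA$,
\[
  (x_t,[B])=\bigl(A_{F,t},\,\omega(\varphi_1)^*B\,\omega(\varphi_2)\bigr)\longrightarrow\tr\bigl(\omega(\varphi_1)e_F\,\omega(\varphi_2)^*B^*\bigr).
\]
The limit is the right-hand side of \eqref{defr}. Since $\cR$ is dense in $\cR^{-N}$, the family $x_t$ converges weakly in each $\cR^N$. The limit is independent of $N$, so it belongs to $\cR$, and it satisfies \eqref{defr}. Uniqueness is clear. Finally, $\eta$ extends continuously to some $\cR^N$, which gives the last assertion.
\end{proof}

\subsection{The inner product}
Let $\pi\in\Irr(\wt G)$ be unitarizable. For $T,T'\in E(\pi)$, the formula
\[
  \eta_{T,T'}(u\otimes\overline v):=\langle Tu,T'v\rangle_{\cH_\pi}
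\]
defines a continuous linear functional on $\cA$. It is $G$-invariant, and we also view it as a functional on $\cR$. For $\varphi_1,\varphi_2\in\mathscr C$ and $A\in\cA$, the maps $T\omega(\varphi_1)$ and $T'\omega(\varphi_2)$ belong to $E(\pi)$, and
\begin{equation}\label{move}
  \eta_{T\omega(\varphi_1),\,T'\omega(\varphi_2)}(A)=\eta_{T,T'}\bigl(\omega(\varphi_1)A\,\omega(\varphi_2)^*\bigr).
\end{equation}

\begin{lem}\label{garding}
For every $T\in E(\pi)$ there is $\varphi\in\mathscr C$ such that $T=T\omega(\varphi)$.
\end{lem}

\begin{proof}
Let $e$ be the projection of $\omega$ onto a finite sum of $\wt K'$-isotypic components such that $Te=T$. By admissibility, the space $\{T\omega(\varphi)e\mid\varphi\in C_c^\infty(\wt G')\}$ is finite-dimensional. An approximate identity gives a sequence in this space which converges pointwise to $T$. Hence the space contains $T$. It remains to note that $\omega(\varphi)e\in\omega(\mathscr C)$.
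\end{proof}

We now prove Theorem \ref{formula}. Let $T\in E(\pi)$, take $\varphi$ as in Lemma \ref{garding}, and choose $F$ with $\omega(\varphi)e_F=\omega(\varphi)$. Then $T_{\xi_\tau}=0$ for $\tau\notin F$. By \eqref{move} and Proposition \ref{limit}, $\eta_{T,T}(A_{F,t})$ has a finite limit as $t\to0$. By \eqref{defS} and monotone convergence, this limit equals
\[
  \sum_{\tau\in F}\deg\cD_\tau\sum_{i,j}\|T(\xi_\tau\otimes y_{\tau,i}\otimes w_j)\|^2,
\]
where $\{y_{\tau,i}\}_i$ is an orthonormal basis of $\tau$. Thus each $T_{\xi_\tau}$ is Hilbert--Schmidt. As the unit vectors $\xi_\tau$ are arbitrary, the first assertion of the theorem is proved.

By polarization, $\beta(T,T')=\lim_{t\to0}\eta_{T,T'}(A_{F,t})$ for all $T,T'\in E(\pi)$ and all sufficiently large $F$. Applying \eqref{move} and Proposition \ref{limit} once more, we obtain
\begin{equation}\label{key}
  \beta\bigl(T\omega(\varphi_1),T'\omega(\varphi_2)\bigr)=\eta_{T,T'}\bigl(r(\varphi_1,\varphi_2)\bigr),\qquad\varphi_1,\varphi_2\in\mathscr C .
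\end{equation}
The right-hand side does not involve the vectors $\xi_\tau$. By Lemma \ref{garding}, $\beta$ is independent of them.

By \eqref{defr}, the right-hand side of \eqref{key} depends on $(\varphi_1,\varphi_2)$ only through the operator $\omega(\varphi_1)\omega(\varphi_2)^*$, and it depends linearly on that operator. Let $k\in\wt K'$, and let $X$ belong to the Lie algebra $\g'$ of $G'$. The space $\omega(\mathscr C)$ is stable under right multiplication by $\omega(k)$ and $\omega(X)$, and
\begin{gather*}
  \bigl(\omega(\varphi_1)\omega(k)\bigr)\bigl(\omega(\varphi_2)\omega(k)\bigr)^*=\omega(\varphi_1)\omega(\varphi_2)^*,\\
  \bigl(\omega(\varphi_1)\omega(X)\bigr)\omega(\varphi_2)^*+\omega(\varphi_1)\bigl(\omega(\varphi_2)\omega(X)\bigr)^*=0 .
\end{gather*}
Choosing $\varphi_1$ and $\varphi_2$ with $T=T\omega(\varphi_1)$ and $T'=T'\omega(\varphi_2)$, we conclude from \eqref{key} that
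\[
  \beta(T\omega(k),T'\omega(k))=\beta(T,T'),\qquad\beta(T\omega(X),T')+\beta(T,T'\omega(X))=0 .
\]
Hence $\beta$ is $(\g',\wt K')$-invariant.

Finally, $\beta$ is positive semi-definite by \eqref{beta}. If $\beta(T,T)=0$, then the independence of the choices gives $T_\xi=0$ for all $\tau$ and all $\xi\in\cD_\tau^\infty$. The spaces $\cD_\tau^\infty\otimes\tau\otimes\omega_-$ span a dense subspace of $\omega$, so $T=0$. This completes the proof of Theorem \ref{formula}.

\begin{proof}[Proof of Corollary $\ref{occur}$]
Suppose that $\theta(\pi)\neq0$. Choose a nonzero $T\in E(\pi)$ with $T=Te_\tau$ for some $\tau$. By Theorem \ref{formula},
\[
  \deg\cD_\tau\cdot\|T_\xi\|^2_{\mathrm{HS}}=\beta(T,T)\,\|\xi\|^2\quad\textrm{for all }\xi\in\cD_\tau^\infty .
\]
Thus $\xi\mapsto T_\xi$ is a nonzero multiple of an equivariant isometry from $\cD_\tau$ into $\dim\tau$ copies of the Hilbert space tensor product of $\cH_\pi$ and $\overline{\cY_-}$.

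Conversely, an embedding of $\cD_\tau$ into this tensor product yields a nonzero continuous $\wt G$-map $\omega\to\cH_\pi$. Since $\omega$ is a smooth representation, this is an element of $\Hom_{\wt G}(\omega,\pi)$.
\end{proof}

\section{Dual pairs with $p\leq d(U)$}\label{secfail}

The following proposition gives the implication (a)$\Rightarrow$(b) of Theorem \ref{main}.

\begin{prop}\label{fail}
Assume that $G$ is noncompact and $1\leq q\leq p\leq d(U)$. Then there is a unitarizable $\pi\in\Irr(\wt G)$ such that $\Theta(\pi)$ is not unitarizable.
\end{prop}

We keep these assumptions throughout the section. Identify $V_+$ with $D^p$, so that $K_+$ is the group of unitary $p\times p$ matrices over $D$. Let $C$ be the Casimir operator of $\wt K_+$ for the form $\re\tr(XY)$, and let $C(\tau)\geq0$ be its eigenvalue on $\tau$. Put
\[
  \nu:=\frac\delta2\,(d(U)+1-p)>0 .
\]
To each $A\in\cA_+$ we attach the smooth function
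\[
  F_A(k):=\tr\bigl(\omega_+(k)^{-1}A\bigr),\qquad k\in\wt K_+ .
\]
The map $A\mapsto F_A$ is continuous and $G$-invariant. It is the compact picture of Rallis's map to a degenerate principal series of $\mathrm G(V_+\oplus(V_+)^-)$; see \cite{Ra,KR,LZ}.

For a $p\times p$ matrix $Z$ over $D$, put
\[
  X_Z:=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}\qquad\textrm{and}\qquad\phi_Z(k):=\re\tr(Z^*k).
\]
Here $X_Z$ belongs to the Lie algebra of $\mathrm G(V_+\oplus(V_+)^-)$, and $\phi_Z$ is a function on $K_+$. The next lemma is a case of the spectrum generating identity of Branson, \'Olafsson and \O rsted \cite{BOO}. We include a proof to fix the constant.

\begin{lem}\label{spectrum}
For all $A\in\cA_+$,
\[
  F_{X_Z\cdot A}=C(\phi_ZF_A)-\phi_Z\,CF_A+\nu\,\phi_ZF_A .
\]
\end{lem}

\begin{proof}
For an isometry $g=(g_{ij})_{1\leq i,j\leq2}$ of $V_+\oplus(V_+)^-$ and $k\in K_+$, put
\[
  g\cdot k:=(g_{11}k+g_{12})(g_{21}k+g_{22})^{-1}\in K_+ .
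\]
The element $(g\cdot k,1)^{-1}\,g\,(k,1)$ stabilizes the diagonal and acts on it by $g_{21}k+g_{22}$. For $g$ near the identity, everything lifts to the covering groups by continuity, and \eqref{trace} gives
\[
  F_{g\cdot A}(g\cdot k)=|{\det}_\R(g_{21}k+g_{22})|^{\dim U/2}F_A(k).
\]
Differentiating along $\exp(tX_Z)$, we obtain
\[
  F_{X_Z\cdot A}=-Y_ZF_A+\frac{\delta\dim U}{2}\,\phi_ZF_A ,
\]
where $Y_Z$ is the vector field $k\mapsto Z-kZ^*k$.

Equip $K_+$ with the Riemannian metric $\re\tr(X^*Y)$. Then $C$ is the non-negative Laplacian, and $Y_Z$ is twice the gradient of $\phi_Z$. Hence
\[
  -Y_ZF=C(\phi_ZF)-\phi_Z\,CF-(C\phi_Z)F .
\]
The function $\phi_Z$ is a matrix coefficient of the standard representation, on which $C$ acts by $\frac12\delta(p+1)-1$. The lemma follows, since $\frac12\delta(\dim U-p-1)+1=\nu$ by \eqref{defd}.
\end{proof}

\begin{lem}\label{types}
There are two distinct representations $\tau$ and $\tau'$ in \eqref{compactpair} such that $\tau'$ occurs in $\tau\otimes(V_+\otimes_\R\C)$, and $\gamma:=C(\tau')-C(\tau)$ satisfies $|\gamma|\leq\nu$.
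\end{lem}

\begin{proof}
We read off the representations from the Fock model of $\omega_+$ (see \cite{KV}), using the notation of Table \ref{table1}.

Suppose that $D=\R$, so that $\nu=\frac12(2n+1-p)\geq\frac12$. Up to a fixed character of finite order, $\wedge^i\C^p$ occurs for $0\leq i\leq\min(n,p)$, with Casimir eigenvalue $\frac12i(p-i)$. Take $j:=\min(n,p)$, $\tau:=\wedge^{j-1}\C^p$ and $\tau':=\wedge^j\C^p$. Then $\gamma=\frac12(p+1-2j)$. If $n\leq p$, then $\gamma=1-\nu$. If $p<n$, then $|\gamma|=\frac12(p-1)<\nu$. In both cases $|\gamma|\leq\nu$.

Suppose that $D=\C$, so that $a,b\geq1$ and $\nu=a+b-p\geq1$. After interchanging $a$ and $b$ if necessary, ${\det}^{(a-b)/2}\otimes\wedge^i\C^p$ occurs for $0\leq i\leq\min(a,p)$. Take $j:=\min(a,p)$, and let $\tau$ and $\tau'$ correspond to $i=j-1$ and $i=j$. The Casimir eigenvalue for the highest weight $\lambda$ is $\sum_l\lambda_l(\lambda_l+p+1-2l)$. Hence $\gamma=a-b+p+2-2j$. If $a\leq p$, then $\gamma=2-\nu$. If $p<a$, then $\gamma=\nu+2-2b$ and $1\leq b<\nu$. In both cases $|\gamma|\leq\nu$.

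Suppose that $D=\HH$, so that $p\leq n-2$ and $\nu=2(n-p)-1\geq3$. The representations $\tau$ and $\tau'$ of $\mathrm{Sp}(p)$ with highest weights $(1,\dots,1,0)$ and $(1,\dots,1,1)$ both occur. The Casimir eigenvalue for the highest weight $\lambda$ is $\sum_l\lambda_l(\lambda_l+2p+2-2l)$. Hence $\gamma=3\leq\nu$.
\end{proof}

We are ready to prove Proposition \ref{fail}. Suppose, to the contrary, that $\Theta(\pi)$ is unitarizable for all unitarizable $\pi$. Identify $V_-$ with a subspace of $(V_+)^-$, and let $V_0$ be its orthogonal complement there. Then
\[
  V_+\oplus(V_+)^-=V\oplus V_0\qquad\textrm{and}\qquad\cA_+=\omega\hot\omega_0 ,
\]
where $\omega_0$ is the oscillator representation attached to $V_0$. Normalize the action of $\wt G$ on $\omega_0$ by a unitary character, so that its action on $\cA_+$ is conjugation. The group $K_0:=\mathrm G(V_0)$ is compact. Hence each nonzero $\wt K_0$-isotypic component of $\omega_0$ has the form $\pi_\kappa^\vee\otimes\kappa$, with $\pi_\kappa\in\Irr(\wt G)$ unitarizable.

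For $\sigma$ in \eqref{compactpair}, let $\cF_\sigma$ be the finite-dimensional space of matrix coefficients of $\sigma^\vee$, and put $\cF:=\bigoplus_\sigma\cF_\sigma$. This is the space of $\wt K_+$-finite functions in the image of $A\mapsto F_A$. It is a $(\g',\wt K')$-module with a commuting action of $\wt K_0$, and $\cF_\sigma$ is its $\sigma$-isotypic component under $\wt K_+$. Since $A\mapsto F_A$ is continuous and $G$-invariant, the $\kappa$-isotypic component of $\cF$ is a quotient of the Harish-Chandra module of $\Theta(\pi_\kappa)\otimes\kappa$. By our assumption, $\cF$ therefore has a $(\g',\wt K')$-invariant inner product.

Take $\tau$, $\tau'$ and $\gamma$ as in Lemma \ref{types}, and let $\Pi$ and $\Pi'$ be the isotypic projections onto $\cF_\tau$ and $\cF_{\tau'}$. The functions $\phi_Z$ span the matrix coefficients of $V_+\otimes_\R\C$. Hence
\[
  M:=\Pi'\,\phi_Z\,\Pi
\]
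is nonzero for some $Z$. The element $X_Z$ belongs to $\g'$ precisely when $Z$ vanishes on $V_0$. As $q\geq1$, the right translates of such matrices under $K_+$ span all matrices. Right translations commute with $\Pi$ and $\Pi'$, so we may choose $Z$ with $M\neq0$ and $X_Z\in\g'$.

Let $M^*=\Pi\,\phi_Z\,\Pi'$ be the adjoint of $M$ in $L^2(\wt K_+)$. By Lemma \ref{spectrum},
\[
  L:=\Pi'X_Z\Pi=(\nu+\gamma)M\qquad\textrm{and}\qquad L':=\Pi X_Z\Pi'=(\nu-\gamma)M^* .
\]
Thus $\tr(L'L)=(\nu^2-\gamma^2)\tr(M^*M)\geq0$. For the invariant inner product on $\cF$, the spaces $\cF_\sigma$ are mutually orthogonal and $X_Z$ is skew-Hermitian. So $-L'$ is the adjoint of $L$ for that inner product, and the inequality forces $L=0$ and $L'=0$. Then $\nu+\gamma=\nu-\gamma=0$, which contradicts $\nu>0$. This proves Proposition \ref{fail}, and completes the proof of Theorem \ref{main}.

\begin{thebibliography}{BMSZ}

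\bibitem[BS]{BS} Y. Bao and B. Sun, \emph{Coincidence of algebraic and smooth theta correspondences}, Represent. Theory 21 (2017), 458--466.

\bibitem[BMSZ]{BMSZ} D. Barbasch, J.-J. Ma, B. Sun and C.-B. Zhu, \emph{Special unipotent representations of real classical groups: construction and unitarity}, arXiv:1712.05552.

\bibitem[BK]{BK} J. Bernstein and B. Kr\"otz, \emph{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. 199 (2014), 45--111.

\bibitem[BOO]{BOO} T. Branson, G. \'Olafsson and B. \O rsted, \emph{Spectrum generating operators and intertwining operators for representations induced from a maximal parabolic subgroup}, J. Funct. Anal. 135 (1996), 163--205.

\bibitem[Fo]{Fo} G. Folland, \emph{Harmonic analysis in phase space}, Ann. of Math. Studies 122, Princeton University Press, 1989.

\bibitem[HLS]{HLS} M. Harris, J.-S. Li and B. Sun, \emph{Theta correspondences for close unitary groups}, in Arithmetic geometry and automorphic forms, Adv. Lect. Math. 19, International Press, 2011, 265--307.

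\bibitem[He]{He} H. He, \emph{Unitary representations and theta correspondence for type I classical groups}, J. Funct. Anal. 199 (2003), 92--121.

\bibitem[H\"o]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[Ho1]{Ho1} R. Howe, \emph{Reciprocity laws in the theory of dual pairs}, in Representation theory of reductive groups, Progr. Math. 40, Birkh\"auser, 1983, 159--175.

\bibitem[Ho2]{Ho2} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989), 535--552.

\bibitem[KV]{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978), 1--47.

\bibitem[KR]{KR} S. Kudla and S. Rallis, \emph{Degenerate principal series and invariant distributions}, Israel J. Math. 69 (1990), 25--45.

\bibitem[LZ]{LZ} S. T. Lee and C.-B. Zhu, \emph{Degenerate principal series and local theta correspondence}, Trans. Amer. Math. Soc. 350 (1998), 5017--5046.

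\bibitem[Li1]{Li1} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. 97 (1989), 237--255.

\bibitem[Li2]{Li2} J.-S. Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. 61 (1990), 913--937.

\bibitem[LM]{LM} H. Y. Loke and J.-J. Ma, \emph{Invariants and $K$-spectrums of local theta lifts}, Compos. Math. 151 (2015), 179--206.

\bibitem[Ne]{Ne} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959), 572--615.

\bibitem[Pr1]{Pr1} T. Przebinda, \emph{Characters, dual pairs, and unitary representations}, Duke Math. J. 69 (1993), 547--592.

\bibitem[Pr2]{Pr2} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. 70 (1996), 93--102.

\bibitem[Ra]{Ra} S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. 51 (1984), 333--399.

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

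\bibitem[Zh]{Zh} C.-B. Zhu, \emph{Lectures on local theta correspondence}, arXiv:2511.07849.

\end{thebibliography}

\end{document}
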